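\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\Pt}{\mathcal P}
\newcommand{\ds}{\frac{ds}{s}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\vp}{\varphi}

\begin{document}
\title{$H_1$-BMO duality for arbitrary symmetric Markov semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(T_t)$ be a symmetric Markov semigroup on a measure space or a semifinite von Neumann algebra, and let $(P_t)$ be its Poisson semigroup. We prove that the Hardy space of Stein's $g$-function for $(P_t)$ has the BMO space of $(P_t)$ as its dual. There is no further hypothesis, and the constants are absolute. On measure spaces we also determine when duality holds for $(T_t)$ itself. Mei proved it for the area function under a curvature condition, an $L_1$ continuity condition and an $L_{1/2}$ condition. We show that the last condition alone is necessary and sufficient. The continuity condition is necessary and sufficient for the $g$-function.
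\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Stein's Littlewood-Paley inequalities ([St70]) hold on $L_p$, $1<p<\infty$, for every symmetric Markov semigroup. Their natural endpoint is Fefferman's $H_1$-BMO duality ([FS72]). The semigroup versions of this duality in [DY05], [HM09] and [HLMMY] use a doubling metric and kernel or off-diagonal bounds. Recent work without geometry gives the weak type $(1,1)$ of the Poisson $g$-function ([LLL26a]) and the optimal order of the $L_p$ constants ([LLL26b]). Reverse inequalities near $p=1$ on $\mathbb R^n$ are studied in [HXZ24]. A duality theory with hypotheses on the semigroup alone was begun by Mei ([M08], [M12]), and it is our starting point.

Let $\M$ be $L_\infty(\Omega,\mu)$ with $\tau=\int\cdot\,d\mu$, or any von Neumann algebra with a normal faithful semifinite trace $\tau$. Write $|x|^2=x^*x$ and $\la f,\vp\ra=\tau(\vp^*f)$. Let $\T=(T_t)=(e^{-tA})$ be a standard semigroup (Definition \ref{standard}), with gradient form $\Gamma$ and Poisson semigroup $\Pt=(P_t)=(e^{-t\sqrt A})$. Put
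\begin{gather*}
\|\vp\|_{BMO(\T)}=\sup_t\big\|T_t|\vp-T_t\vp|^2\big\|_\infty^{1/2},\\
\|f\|_{*,\T}=\sup\{|\la f,\vp\ra|:\vp\in\M,\ \|\vp\|_{BMO(\T)}\le1\},\\
g_\T(f)=\Big(\int_0^\infty|s\partial_sT_sf|^2\ds\Big)^{1/2},\qquad
S_\Gamma(f)=\Big(\int_0^\infty T_s\Gamma(T_sf)\,ds\Big)^{1/2}.
\end{gather*}
Let $L_1^0=\{f\in L_1:\lim_{t\to\infty}\|P_tf\|_1=0\}$. Let $H_1(\Pt)$ be the space of $f\in L_1^0$ with $\|g_\Pt(f)\|_1<\infty$. The full BMO spaces, which contain unbounded elements, are defined in Section 1.2.

\begin{theorem}\label{A}
For every standard semigroup, $H_1(\Pt)^*=BMO(\Pt)$. For $f\in L_1^0$ and $\vp\in BMO(\Pt)$,
\[
\|g_\Pt(f)\|_1\simeq\|f\|_{*,\Pt},\qquad
\|\vp\|_{BMO(\Pt)}\simeq\|\vp\|_\partial:=\sup_t\Big\|P_t\int_0^t|s\partial_sP_s\vp|^2\ds\Big\|_\infty^{1/2}.
\]
All constants are absolute.
\end{theorem}

In particular $\|f\|_1\le C\|g_\Pt(f)\|_1$ on $L_1^0$, and Fefferman's theorem on $\mathbb R^n$ is dimension free in these norms. The duality and the comparison of the two BMO norms are among the problems listed at the end of [JM12].

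We next ask when $\Pt$ can be replaced by $\T$. Put $M_t=\frac1t\int_0^tT_s\,ds$. Call $\rho$ a \emph{density} if $\rho\in\M$, $\rho\ge0$ and $\tau\rho=1$. Consider the following conditions, for some $c,r>0$.
\begin{itemize}
\item[(i)] $\|T_{t+\varepsilon t}-T_t\|_{L_1\to L_1}\le c\,\varepsilon^r$ for all $\varepsilon,t>0$.
\item[(ii)] $\tau\big[(M_{8t}|T_t\rho|^2)^{1/2}\big]\le c$ for all $t>0$ and all densities $\rho$.
\end{itemize}
Let $H_1(\T)$ and $H_1^S(\T)$ be the completions of the sets of $f\in L_1^0\cap L_2$ on which $\|g_\T(f)\|_1$, respectively $\|S_\Gamma(f)\|_1$, is finite. Theorem 0.2 of [M12] gives $H_1^S(\T)^*=BMO(\T)$ under (i), (ii) and the Bakry-\'Emery condition $\Gamma_2\ge0$.

\begin{theorem}\label{B}
Let $\T$ be a standard semigroup on a sigma-finite measure space.
\begin{itemize}
\item[(a)] $\|g_\T(f)\|_1\simeq\|f\|_{*,\T}$ on $L_1^0\cap L_2$ if and only if {\rm(i)} holds. In that case $H_1(\T)=H_1(\Pt)$ and $H_1(\T)^*=BMO(\T)$.
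\item[(b)] $\|S_\Gamma(f)\|_1\simeq\|f\|_{*,\T}$ on $L_1^0\cap L_2$ if and only if {\rm(ii)} holds. In that case {\rm(i)} holds, $H_1^S(\T)=H_1(\Pt)$ and $H_1^S(\T)^*=BMO(\T)$.
\end{itemize}
The constants depend only on those in {\rm(i)}, respectively {\rm(ii)}.
\end{theorem}

Thus two of Mei's three hypotheses can be removed from the duality, and the third cannot be weakened. His theorem also identifies these spaces with a variance space $bmo(\T)$ and with the Hardy space of the vertical $\Gamma$-function. For those two identifications we remove (i), but we make no claim without $\Gamma_2\ge0$.

The duality inequalities of [M08] and [M12] contain the geometric mean of a vertical and a conical square function. Our main step, Lemma \ref{bellman}, removes the conical factor. It combines Mei's use of decreasing truncated square functions with the Bellman function $\|xC^{1/2}\|_1$, a form of Uhlmann's fidelity ([U76]). For a Bellman proof of the classical duality see [SV07]. The opposite inequality comes from a unitary dilation in a weighted $L_2$ space.

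Noncommutative $H_1$-BMO duality is known for martingales ([PX97]) and for operator-valued functions ([M07], [FHW23]). The semigroup theory for $p>1$ is in [JLX06]. Our arguments are written for general $\M$ unless commutativity is stated. Section 3 gives the part of Theorem \ref{B} that we can prove in that generality.

\section{Preliminaries}

Constants in $\lesssim$ are absolute, except that under a hypothesis such as (i) or (ii) they may depend on its constants. An unmarked norm is an operator norm. We write $\tau(X)^{1/2}$ for $\tau(X^{1/2})$. Inequalities between maps refer to positive arguments.

\subsection{Semigroups of operators}

\begin{definition}\label{standard}
A \emph{standard semigroup} is a weak$^*$ continuous semigroup of normal unital completely positive maps $T_t$ on $\M$ with $\tau(T_t(x)y)=\tau(xT_t(y))$ for $x,y\ge0$.
\end{definition}

Such a semigroup preserves $\tau$. It is strongly continuous and contractive on $L_p$ for $1\le p<\infty$. For a finite complex measure $\nu$ put $T_\nu=\int T_u\,d\nu(u)$. The Kadison-Schwarz inequality gives
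\begin{equation}\label{KS}
|T_\nu x|^2\le\|\nu\|\,T_{|\nu|}|x|^2.
\end{equation}
If $\nu$ is a probability measure, we call $\Lambda=T_\nu$ an \emph{average}. The square root is operator monotone, so for $X\in L_1^+$,
\begin{equation}\label{root}
\Lambda(X^{1/2})\le(\Lambda X)^{1/2},\qquad \tau(X)^{1/2}\le\tau(\Lambda X)^{1/2}.
\end{equation}
We also use $\tau(X+Y)^{1/2}\le\tau(X)^{1/2}+\tau(Y)^{1/2}$ for $X,Y\ge0$.

The operator $P_s$ is the average with kernel $\pi_s(u)=\frac{s}{2\sqrt\pi}u^{-3/2}e^{-s^2/4u}$. Put
\[
Q_s=-s\partial_sP_s,\qquad k_s=-s\partial_s\pi_s,\qquad R_t=t^{-2}\int_0^\infty e^{-u/t^2}T_u\,du.
\]
Then
\begin{equation}\label{ker}
P_y\le\tfrac ytP_t\ \ (y\ge t),\qquad|(s\partial_s)^j\pi_s|\lesssim\pi_{s/2}\ \ (j\le3),\qquad P_{2t}\lesssim P_tR_t.
\end{equation}
For the last bound, scale to $t=1$. The kernel of $P_1R_1$ is at least $c\min(u,1)u^{-3/2}e^{-1/2u}\gtrsim\pi_2(u)$. Differentiation gives
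\begin{equation}\label{rep}
P_yQ_s=\frac s{s+y}Q_{s+y},\qquad 4\int_a^bQ_s^2\ds=P_{2a}+Q_{2a}-(P_b+2Q_b)P_b.
\end{equation}
Since $\int k_a=0$ and $k_a$ concentrates at $0$, we have $Q_a\to0$ strongly as $a\to0$. So the integral in \eqref{rep} tends strongly to the identity on $L_1^0$ as $a\to0$, $b\to\infty$.

We use the column spaces $L_p(\M;K^c)$, where $K$ is a Hilbert space ([PX97], [JLX06, Chapter 2]). For $K=L_2(ds/s)$, a column is a family $x=(x_s)$ with $|x|^2=\int|x_s|^2\ds$ and $\|x\|_p=\||x|\|_p$. The $L_1$ and $L_\infty$ columns are dual under $\la x,b\ra=\tau(b^*x)$. The semigroup acts entrywise, and \eqref{KS} holds for bounded columns. On $L_1$ columns it is contractive and strongly continuous. A \emph{test family} is a step function $b:(0,\infty)\to\M\cap L_1$ of compact support with $|b|^2\le1$. Test families compute the norm, whether it is finite or not:
\begin{equation}\label{test}
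\|x\|_1=\sup_b\Big|\int\la x_s,b_s\ra\ds\Big|.
\end{equation}
They satisfy $\|\int_v^{2a}b_s\ds\|\le1$ for $a\le v\le2a$. Integration by parts therefore gives, for a $C^1$ family of maps $\Theta_s$ on $\M$,
\begin{equation}\label{block}
\Big\|\int_a^{2a}\Theta_sb_s\ds\Big\|\le\|\Theta_a\|+\int_a^{2a}\|\Theta_v'\|\,dv.
\end{equation}

Whenever $S_\Gamma$ occurs, and only then, we assume that the gradient form exists. This means that $\Gamma(x,y)=\lim_{t\to0}\frac1{2t}(T_t(x^*y)-T_t(x)^*T_t(y))$ exists in $L_1$ for $x,y\in D(A^{1/2})\subset L_2$. Write $\Gamma(x)=\Gamma(x,x)$. The matrices $[\Gamma(x_i,x_j)]$ are positive, and $\tau\Gamma(x,y)=\la A^{1/2}y,A^{1/2}x\ra$. Differentiating $T_{t-s}|T_sx|^2$ gives Meyer's identity
\begin{equation}\label{meyer}
T_t|x|^2-|T_tx|^2=2\int_0^tT_{t-s}\Gamma(T_sx)\,ds,\qquad x\in L_2.
\end{equation}

Let $B$ be a continuous $L_1$-valued sesquilinear form on a Hilbert space, with all matrices $[B(x_i,x_j)]$ positive. Then $\tau(B(x,x))^{1/2}$ is a lower semicontinuous seminorm with values in $[0,\infty]$. For the triangle inequality, write the $2\times2$ matrix as $Y^*Y$ and add the columns of $Y$. Semicontinuity is Fatou's lemma. Such seminorms satisfy Minkowski's integral inequality. One example is $\|S_\Gamma(\cdot)\|_1$ on $L_2$.

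The next lemma is a form of Kato's criterion ([K70]).

\begin{lemma}\label{kato}
Let $U_u=e^{-uB}$ be a strongly continuous contraction semigroup on a Banach space. Suppose that $\|U_{nh}(I-U_h)\|\le1$ for some integer $n$ and all $h>0$. Then $U$ is bounded analytic, with $\|uBU_u\|\le C_n$.
\end{lemma}

\begin{proof}
Let $p(z)=z^n(1-z)$. As $|p(-1)|=2$, the operator $p(-1)-p(U_h)$ has an inverse of norm at most $1$. Since $1+z$ divides $p(-1)-p(z)$, we get $\|(I+U_h)^{-1}\|\le C_n'$. For real $\lambda\ne0$ and $h=\pi/|\lambda|$,
\[
(i\lambda+B)\int_0^he^{-i\lambda u}U_u\,du=I+U_h.
\]
Hence $\|(i\lambda+B)^{-1}\|\le\pi C_n'/|\lambda|$, which is the resolvent criterion for bounded analyticity.
\end{proof}

So (i) implies $\|y^jA^jT_y\|\lesssim1$ on $L_1$ and on $\M$, for $j=1,2$.

\subsection{BMO spaces associated with semigroups of operators}

For an average $\Lambda$ we have $\tau(\rho\Lambda|x|^2)=\|x(\Lambda\rho)^{1/2}\|_2^2$. Hence
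\begin{equation}\label{atom}
\|\Lambda|x|^2\|^{1/2}=\sup\{|\la h(\Lambda\rho)^{1/2},x\ra|:\rho\text{ a density},\ h\in\M,\ \|h\|_2\le1\}.
\end{equation}
This is a weak$^*$ lower semicontinuous seminorm. By \eqref{KS}, $T_\nu$ has norm at most $\|\nu\|$ for it.

As in [JM12], unbounded elements are described by their Poisson derivatives. A \emph{generalized element} $\vp$ is a bounded family in $\M$, written $(Q_s\vp)_{s>0}$, such that $P_y(Q_s\vp)=\frac s{s+y}Q_{s+y}\vp$. Every element of $\M$ defines one, and the fixed points of $\T$ define $0$. Put $\vp_{a,b}=\int_a^bQ_s\vp\ds\in\M$, which stands for $P_a\vp-P_b\vp$. The defining relation gives
\begin{equation}\label{gen}
Q_y(Q_s\vp)=Q_s(Q_y\vp),\qquad Q_s\vp_{a,b}=(P_a-P_b)Q_s\vp\to Q_s\vp
\end{equation}
as $a\to0$, $b\to\infty$. The convergence is in norm, locally uniformly in $s$.

The space $BMO(\T)$ consists of the generalized elements with finite norm $\sup_{a<b}\|\vp_{a,b}\|_{BMO(\T)}$, and likewise for $\Pt$. On $\M$ this agrees with the original seminorm up to a factor $2$, by \eqref{atom}. If $\tau(1)<\infty$, the $\vp_{a,b}$ are bounded in $L_2$, so $\vp$ comes from an element of $L_2$. Write $\beta(\vp)=\sup_s\|Q_s\vp\|$. For commutative $\M$ put $\|\vp\|_{BMO_p(\T)}=\sup_t\|T_t|\vp-T_t\vp|^p\|^{1/p}$.

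Estimates of the following kind go back to [JM12].

\begin{lemma}\label{compare}
Let $\vp\in\M$.
\begin{itemize}
\item[(a)] $\beta(\vp)\lesssim\|\vp\|_{BMO(\Pt)}$ and $\beta(\vp)\lesssim\|\vp\|_\partial$. The second bound also holds for generalized elements.
\item[(b)] $\|\vp\|_{BMO(\Pt)}\lesssim\|\vp\|_{BMO(\T)}$. The same holds for $BMO_1$ if $\M$ is commutative.
\item[(c)] Under {\rm(i)}, $\|\vp\|_{BMO(\T)}\lesssim\|\vp\|_{BMO(\Pt)}$. Hence $BMO(\T)=BMO(\Pt)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $Q_{2t}\vp=Q_{2t}(\vp-P_t\vp)+\frac23Q_{3t}\vp$ and $|Q_{2t}x|^2\lesssim P_t|x|^2$. So $\beta\le C\|\vp\|_{BMO(\Pt)}+\frac23\beta$. Next, for $t/2\le s\le t$,
\[
|Q_{2t}\vp|^2=\big|\tfrac{2t}sP_{2t-s}Q_s\vp\big|^2\le24P_t|Q_s\vp|^2.
\]
Integrate in $s$ to get the second bound.

(b) Let $p=2$, or $p=1$ in the commutative case. Put $[x]_v=\|T_v|x|^p\|^{1/p}$, which decreases in $v$. Suppose $[\vp-T_u\vp]_u\le1$ for all $u$. Then $\|T_u\vp-T_{2u}\vp\|\le1$. Telescoping gives $[\vp-T_u\vp]_v\le2+\log_2^+(u/v)$. By convexity and scaling,
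\[
\|P_t|\vp-P_t\vp|^p\|\le\iint\pi_1(u)\pi_1(v)(2+\log_2^+(u/v))^p\,du\,dv\lesssim1.
\]

(c) Take $p=2$ and $\|\vp\|_{BMO(\Pt)}\le1$. Put $x_t=\vp-P_{\sqrt t}\vp$ and $D=\sup_t[x_t]_t<\infty$. By (a), $[x_t]_{t/2}\le D+C$. For $\varepsilon\le1$ we have $M_{\varepsilon t}T_t\lesssim\varepsilon^{-1}P_{\sqrt t}$. Also (i) gives $\|(I-M_{\varepsilon t})T_{t/2}\|\le c(2\varepsilon)^r$. Hence
\[
D^2\le C\varepsilon^{-1}+c(2\varepsilon)^r(D+C)^2,
\]
and a small $\varepsilon$ gives $D\lesssim1$. Finally $\vp-T_t\vp=(I-T_t)x_t+(I-T_t)P_{\sqrt t}\vp$. The first term has $[\,\cdot\,]_t\le2D$. The second has norm at most $t\|AP_{\sqrt t}\vp\|=4\|Q_{\sqrt t/2}^2\vp\|\lesssim1$.
\end{proof}

\section{Proof of Theorems \ref{A} and \ref{B}}

We begin with the key lemma.

\begin{lemma}\label{bellman}
Let $x_k,q_k$ be $L_1$ columns, $b_k$ bounded columns and $\Lambda_k$ averages. Put $C_0=0$ and $C_{k+1}=\Lambda_kC_k+|b_k|^2$. Suppose that for $0\le k<N$,
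\[
x_{k+1}=\Lambda_kx_k,\qquad|x_{k+1}|^2+|q_k|^2\le|x_k|^2,\qquad C_{k+1}\le1.
\]
Then $\sum_{k<N}|\la q_k,b_k\ra|\le3\|x_0\|_1$.
\end{lemma}

\begin{proof}
For $0\le C\le1$ put $\Phi(x,C)=\|xC^{1/2}\|_1=\||x|C^{1/2}\|_1$. An inequality $|y|^2\le|z|^2$ is equivalent to $y=uz$ for some contraction $u$. So $\Phi(x,C)$ increases with $|x|^2$, and
\[
\Phi(x,C)=\sup\{|\la x,b\ra|:|b|^2\le C\}.
\]
If $|b|^2\le C_k$, then $|\Lambda_kb|^2\le\Lambda_kC_k$. By symmetry of $\Lambda_k$,
\begin{equation}\label{b1}
\Phi(x_{k+1},C_k)\le\Phi(x_k,\Lambda_kC_k).
\end{equation}
Pair $x_{k+1}\oplus q_k$ with $b\oplus\theta b_k$, where $|b|^2\le\Lambda_kC_k$ and $\theta$ is a unimodular scalar. This gives
\begin{equation}\label{b2}
\Phi(x_{k+1},\Lambda_kC_k)+|\la q_k,b_k\ra|\le\Phi(x_{k+1}\oplus q_k,C_{k+1})\le\Phi(x_k,C_{k+1}).
\end{equation}
Put $\delta_k=\|x_k\|_1-\|x_{k+1}\|_1$. Since $|x_k|\ge|x_{k+1}|$, we have $\delta_k=\||x_k|-|x_{k+1}|\|_1$. By the triangle inequality,
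\begin{equation}\label{b3}
\Phi(x_k,C)\le\Phi(x_{k+1},C)+\delta_k,\qquad0\le C\le1.
\end{equation}
Apply \eqref{b3}, \eqref{b1}, \eqref{b3}, \eqref{b2}, \eqref{b3} in this order. We obtain
\[
\Phi(x_k,C_k)+|\la q_k,b_k\ra|\le\Phi(x_{k+1},C_{k+1})+3\delta_k.
\]
Sum over $k$ and use $\Phi(x_N,C_N)\le\|x_N\|_1$.
\end{proof}

\begin{lemma}\label{feff}
For $f\in H_1(\Pt)$ and a generalized element $\vp$,
\[
\int_0^\infty|\la Q_sf,Q_s\vp\ra|\ds\lesssim\|g_\Pt(f)\|_1\|\vp\|_\partial.
\]
\end{lemma}

\begin{proof}
Let $F=(Q_sf)_s$. By \eqref{rep} and a change of variable,
\begin{equation}\label{tail}
|P_yF|^2=\int_y^\infty\Big(1-\frac ys\Big)|Q_sf|^2\ds.
\end{equation}
Hence $|P_yF|^2-|P_{2y}F|^2\ge\frac14\int_{2y}^{4y}|Q_sf|^2\ds$. Let $y_k=2^ky_0$ and $I_k=[2y_k,4y_k]$. We use Lemma \ref{bellman} with
\[
\Lambda_k=P_{y_k},\quad x_k=P_{y_k}F,\quad q_k=\tfrac12F1_{I_k},\quad b_k=(\theta_sQ_s\vp)_{s\in I_k}.
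\]
Here the unimodular scalars $\theta_s$ make $\la Q_sf,\theta_sQ_s\vp\ra$ nonnegative. We have
\[
C_{k+1}=\sum_{j\le k}P_{y_{k+1}-y_{j+1}}|b_j|^2.
\]
For $j\le k-2$ we have $I_j\subset(0,y_k]$, and $P_{y_{k+1}-y_{j+1}}\le2P_{y_k}$ by \eqref{ker}. Each of the other two terms is at most $\beta(\vp)^2$. So $C_{k+1}\lesssim\|\vp\|_\partial^2$ by Lemma \ref{compare}(a). Normalize $\vp$, apply Lemma \ref{bellman}, and let $N\to\infty$, $y_0\to0$.
\end{proof}

Fix $t>0$ and a density $\rho$. Put $w=R_t\rho$, so that $T_uw\le e^{u/t^2}w$. Let $L_2(w)$ be the Hilbert space obtained from $\M$ with $\|x\|_w^2=\tau(w|x|^2)$. By \eqref{KS},
\[
U_u=e^{-u/t^2}T_u
\]
is a contraction semigroup on $L_2(w)$. It is weakly continuous, hence strongly continuous. Put $\widetilde Q_s=\int k_s(u)U_u\,du$ and $D_s=Q_s-\widetilde Q_s$. The kernels of $D_s$ and $s\partial_sD_s$ are bounded by $Csu^{-3/2}\min(1,u/t^2)$. So both have total mass $\lesssim s/t$.

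\begin{lemma}\label{dil}
For $x\in\M$ and a test family $b$,
\[
R_t\int_0^\infty|\widetilde Q_sx|^2\ds\le\tfrac12R_t|x|^2,\qquad
R_t\Big|\int_0^\infty\widetilde Q_sb_s\ds\Big|^2\le\tfrac12.
\]
\end{lemma}

\begin{proof}
By Sz.-Nagy's theorem, $U_u$ is the compression of a unitary group $e^{-iuH}$. So $\widetilde Q_s$ is the compression of the normal operator $m_s(H)$, where $m_s(\lambda)=s\sqrt{i\lambda}\,e^{-s\sqrt{i\lambda}}$. For real $\lambda$,
\[
\int_0^\infty|m_s(\lambda)|^2\ds=\int_0^\infty s|\lambda|e^{-s\sqrt{2|\lambda|}}\,ds\le\tfrac12.
\]
Thus $\int\|\widetilde Q_sx\|_w^2\ds\le\frac12\|x\|_w^2$ and $\|\int\widetilde Q_sb_s\ds\|_w^2\le\frac12\int\|b_s\|_w^2\ds\le\frac12$. Now use $\|x\|_w^2=\tau(\rho R_t|x|^2)$ and let $\rho$ vary.
\end{proof}

\begin{lemma}\label{synth}
{\rm(a)} $\|\vp\|_\partial\lesssim\|\vp\|_{BMO(\Pt)}$ for every generalized element $\vp$.

{\rm(b)} $\|\int Q_sb_s\ds\|_{BMO(\Pt)}\lesssim1$ for every test family $b$.
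\end{lemma}

\begin{proof}
(a) By \eqref{gen} we may assume $\vp\in\M$ and $\|\vp\|_{BMO(\Pt)}\le1$. With $x=\vp-P_t\vp$,
\[
Q_s\vp=\widetilde Q_sx+D_sx+P_tQ_s\vp.
\]
By \eqref{ker} and Lemma \ref{dil}, $P_{2t}\int|\widetilde Q_sx|^2\ds\lesssim R_tP_t|x|^2\le1$. By \eqref{KS}, $\|P_{2t}|D_sx|^2\|\lesssim(s/t)^2$. Also $\|P_tQ_s\vp\|\le\beta(\vp)s/t\lesssim s/t$. Integrate over $0<s<2t$.

(b) Split the integral as
\[
\vp_0+\vp_1+\vp_2=\int_0^t\widetilde Q_sb_s\ds+\int_0^tD_sb_s\ds+\int_t^\infty Q_sb_s\ds.
\]
By \eqref{ker} and Lemma \ref{dil}, $\|P_{2t}|\vp_0|^2\|\lesssim1$. Summing \eqref{block} over dyadic intervals gives $\|\vp_1\|\lesssim1$. The maps $\Theta_s=(I-P_{2t})Q_s=s\int_s^{s+2t}\partial_y^2P_y\,dy$ satisfy $\|\Theta_s\|+\|s\Theta_s'\|\lesssim t/s$. So \eqref{block} also gives $\|(I-P_{2t})\vp_2\|\lesssim1$. These three bounds control the BMO expression at time $2t$, and $t$ is arbitrary.
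\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
For $f\in H_1(\Pt)$ and $\|\vp\|_\partial<\infty$ define
\[
\ell_\vp(f)=4\int_0^\infty\la Q_sf,Q_s\vp\ra\ds.
\]
By \eqref{rep}, $\ell_\vp(f)=\la f,\vp\ra$ when $\vp\in\M$. Lemmas \ref{feff} and \ref{synth}(a) give
\begin{equation}\label{cycle}
\|\ell_\vp\|\lesssim\|\vp\|_\partial\lesssim\|\vp\|_{BMO(\Pt)}.
\end{equation}
So $\|f\|_{*,\Pt}\lesssim\|g_\Pt(f)\|_1$. The converse follows from \eqref{test} and Lemma \ref{synth}(b). The norm $\|\cdot\|_{*,\Pt}$ dominates $\frac12\|\cdot\|_1$ and is lower semicontinuous on $L_1$. Hence $H_1(\Pt)$ is complete.

The semigroup $\T$ is contractive and strongly continuous on $H_1(\Pt)$. By \eqref{tail}, $P_bf\to0$ in $H_1(\Pt)$. So \eqref{rep} gives
\begin{equation}\label{conv}
4\int_a^bQ_s^2f\ds\to f\quad\text{in }H_1(\Pt).
\end{equation}
By Lemma \ref{compare}(a), $Q_s$ maps $L_1$ into $H_1(\Pt)$ with uniformly bounded norm. With \eqref{conv}, this shows that $H_1(\Pt)\cap L_2$ is dense in $H_1(\Pt)$.

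Let $\ell\in H_1(\Pt)^*$. The formula $\la x,Q_s\vp\ra=\ell(Q_sx)$, $x\in L_1$, defines a generalized element $\vp$. It satisfies $\la x,\vp_{a,b}\ra=\ell(P_ax-P_bx)$. Take $x=(I-P_t)(h(P_t\rho)^{1/2})$ with $h,\rho$ as in \eqref{atom}. Then $x\in L_1^0$ and $\|x\|_{*,\Pt}\le1$, so $|\la x,\vp_{a,b}\ra|\lesssim\|\ell\|$. By \eqref{atom}, $\|\vp\|_{BMO(\Pt)}\lesssim\|\ell\|$. By \eqref{conv}, $\ell=\ell_\vp$.

It remains to see that $\ell_\vp$ determines $\vp$. By \eqref{gen}, \eqref{rep} and $\|P_bQ_y\vp\|\to0$,
\[
\ell_\vp(Q_yx)=4\int_0^\infty\la Q_s^2x,Q_y\vp\ra\ds=\la x,Q_y\vp\ra.
\]
So $\vp\mapsto\ell_\vp$ is a conjugate linear bijection, and the three norms in \eqref{cycle} are equivalent.
\end{proof}

One consequence is a John-Nirenberg inequality without curvature.

\begin{corollary}\label{JN}
If $\M$ is commutative and $1\le p<\infty$, then $\|\vp\|_{BMO_p(\Pt)}\simeq\|\vp\|_{BMO(\Pt)}$ on $\M$. The constants depend only on $p$.
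\end{corollary}

\begin{proof}
We use the following result ([X25]). For a strongly continuous semigroup of positive contractions on a single space $L_q$, $1<q<\infty$, the Poisson $g$-function is bounded on $L_q$ by a constant depending only on $q$.

Let $p>2$. The maps $U_u$ are positive contractions on $L_p(w\,d\mu)$. Apply the result to their adjoints and dualize. In the proof of Lemma \ref{synth}(b) this gives $\|R_t|\vp_0|^p\|^{1/p}\le C_p$. So that lemma holds with $BMO_p(\Pt)$. By \eqref{test}, $(I-P_t)(hP_t\rho)$ has $H_1(\Pt)$ norm at most $C_p$ whenever $\rho$ is a density and $\tau(|h|^{p'}P_t\rho)\le1$. Pairing with $\vp$ gives $\|\vp\|_{BMO_p(\Pt)}\le C_p\|\vp\|_{BMO(\Pt)}$. The rest follows from H\"older's inequality $\|\vp\|_{BMO_2}\le\|\vp\|_{BMO_1}^{1/3}\|\vp\|_{BMO_4}^{2/3}$.
\end{proof}

We turn to Theorem \ref{B}. One half of each equivalence needs no hypothesis. The weighted Cauchy-Schwarz step below is the one used in [PX97] and [M12].

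\begin{lemma}\label{chain}
For $f\in L_1^0\cap L_2$,
\[
\|f\|_{*,\T}\lesssim\|g_\Pt(f)\|_1\le\sqrt2\,\|g_\T(f)\|_1\le2\sqrt2\,\|S_\Gamma(f)\|_1.
\]
\end{lemma}

\begin{proof}
The first inequality follows from Lemma \ref{compare}(b) and Theorem \ref{A}. The second follows from $Q_s=2\int\pi_1(v)\,s^2vAT_{s^2v}\,dv$ and Minkowski's inequality.

For the third, assume $S=S_\Gamma(f)\in L_1$. Put
\[
W_t=\Big(\int_0^\infty T_v\Gamma(T_{t+v}f)\,dv\Big)^{1/2},\qquad Z_t=(T_tW_{2t}^2)^{1/2},\qquad\omega(t)=\tau W_t.
\]
Since $T_tW_t^2\le S^2$, \eqref{root} gives $T_tW_t\le S$ and $\omega(t)\le\tau S$. It also gives $\tau Z_t\ge\omega(2t)$.

Fix $t$ and $b\in\M\cap L_1$. With $\xi_1=T_{t-v}b$ and $\xi_2=T_{t+v}f$, form the positive matrix
\[
\int_0^t\big[T_v\Gamma(\xi_i,\xi_j)\big]\,dv=\begin{pmatrix}X&z\\z^*&Y\end{pmatrix}.
\]
Here $X\le\frac12T_t|b|^2$ by \eqref{meyer}, $Y=W_t^2-Z_t^2$, and $\tau z=\la tAT_{2t}f,b\ra$. Positivity gives $z=X^{1/2}uY^{1/2}$ for a contraction $u$. Hence
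\[
|\tau z|^2\le\tau\big(Y(W_t+\varepsilon)^{-1}\big)\,\tau\big(X(W_t+\varepsilon)\big).
\]
With $V=W_t-Z_t\ge0$ we have $Y=W_tV+VW_t-V^2$. So the first factor is at most $2\tau V$. Letting $\varepsilon\to0$ gives
\[
|\la tAT_{2t}f,b\ra|^2\le(\omega(t)-\omega(2t))\,\tau(S|b|^2).
\]
Now $\int_0^\infty(\omega(t)-\omega(2t))\frac{dt}t\le\tau S$. So $\int|\la tAT_{2t}f,b_t\ra|\frac{dt}t\le\tau S$ for every test family. By \eqref{test}, $\|g_\T(f)\|_1\le2\tau S$.
\end{proof}

\begin{lemma}\label{geti}
Each of the following implies {\rm(i)} with $r=\frac12$.
\begin{itemize}
\item[(a)] $\|g_\T(f)\|_1\lesssim\|f\|_{*,\T}$ on $L_1^0\cap L_2$.
\item[(b)] Condition {\rm(ii)}.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $x\in L_1\cap L_2$ and $f=(T_t-T_{2t})x\in L_1^0$. By \eqref{KS},
\begin{equation}\label{diff}
\|(T_t-T_{2t})x\|_{*,\T}\le\|x\|_1.
\end{equation}
By \eqref{test}, $\|T_tf-T_{t+h}f\|_1\le(h/t)^{1/2}\|g_\T(f)\|_1$. Thus
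\[
\|(I-T_h)(T_{2t}-T_{3t})x\|_1\lesssim(h/t)^{1/2}\|x\|_1.
\]
Sum over the times $(3/2)^kt$, and note that $(I-T_h)T_yx\to0$ in $L_2$ as $y\to\infty$. Fatou's lemma gives $\|(I-T_h)T_{2t}x\|_1\lesssim(h/t)^{1/2}\|x\|_1$.

(b) Let $\rho$ be a density and $p=T_t\rho$. Put $w_0=(M_tp^2)^{1/2}$ and $w_1=(8M_{8t}p^2)^{1/2}$. Then $T_vw_0^2\le w_1^2$ for $0\le v\le7t$, and $\tau w_0\le\tau w_1\lesssim1$. Let $J_i$ be right multiplication by $w_i$ on $L_2$. By \eqref{KS}, $\|J_0T_vy\|_2\le\|J_1y\|_2$ for these $v$.

Let $\varepsilon\le1$ and $\Theta=T_t-T_{t+\varepsilon t}$. On $L_2$ we have $\|\Theta\|\le\varepsilon$, so in the order of Hilbert space operators
\[
(\Theta J_0\Theta)^2\le\varepsilon^2\,\Theta J_0^2\Theta\le4\varepsilon^2J_1^2.
\]
Taking square roots gives $\tau(w_0|\Theta y|^2)\le2\varepsilon\,\tau(w_1|y|^2)$.

Let $b\in\M\cap L_2$ with $\|b\|\le1$. Over $([0,t],du/t)$ consider the columns $X=(T_up)_u$ and $B=(\Theta T_{t-u}b)_u$. Since $|X|^2\le w_0^2$, the Cauchy-Schwarz inequality gives
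\[
|\la\Theta T_{2t}\rho,b\ra|^2=|\la X,B\ra|^2\le(\tau w_0)\,\tau(w_0|B|^2)\le2\varepsilon(\tau w_0)(\tau w_1).
\]
So $\|(T_{3t}-T_{3t+\varepsilon t})\rho\|_1\lesssim\varepsilon^{1/2}$, and (i) follows.
\end{proof}

The next estimate is taken from Mei's proof of [M12, Theorem 0.2]. It uses no curvature.

\begin{lemma}\label{atoms}
Assume {\rm(ii)}. If $a\in L_1\cap\M$ and $f=a-T_ta$, then
\[
\|S_\Gamma(f)\|_1\lesssim\tau(M_{8t}|a|^2)^{1/2}+\|a\|_1.
\]
\end{lemma}

\begin{proof}
For $0\le u,s\le y$ we have $M_yT_yT_{u+s}\le4M_{4y}T_{y-s}$. So \eqref{root} and \eqref{meyer} give
\[
\tau\Big(\int_0^yT_{u+s}\Gamma(T_sx)\,ds\Big)^{1/2}\le\tau(2M_{4y}T_y|x|^2)^{1/2}.
\]
Take $y=t$, $u=0$, $x=f$, and use $|f|^2\le2|a|^2+2T_t|a|^2$. The interval $(0,t)$ contributes at most $4\tau(M_{8t}|a|^2)^{1/2}$ to $\|S_\Gamma(f)\|_1$.

Next take $u=y=2^nt$ and $x=T_yf=T_{3y/4}z$, where $z=T_{y/4}f$. The interval $(y,2y)$ contributes at most $\tau(3M_{6y}|T_{3y/4}z|^2)^{1/2}$. Split $z$ into four positive parts and apply (ii). This bounds the contribution by $C\|z\|_1$. By Lemma \ref{geti}(b), $\|z\|_1\lesssim2^{-n/2}\|a\|_1$. Sum over $n\ge0$.
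\end{proof}

The necessity of (ii) takes two steps. The first gives (ii) with a shorter averaging time.

\begin{lemma}\label{small}
Suppose $\|S_\Gamma(f)\|_1\lesssim\|f\|_{*,\T}$ on $L_1^0\cap L_2$. Then for all $t>0$ and all densities $\rho$,
\begin{equation}\label{iismall}
\tau(M_t|T_{2t}\rho|^2)^{1/2}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
Condition (i) holds by Lemmas \ref{chain} and \ref{geti}(a). With $y_k=(3/2)^ky$ we have $AT_{2y}=\sum_k(T_{y_k}-T_{2y_k})AT_{y_k}$. So \eqref{diff}, Lemma \ref{kato} and the hypothesis give
\[
\|S_\Gamma(A^jT_y\rho)\|_1\lesssim y^{-j},\qquad j=1,2.
\]
Consider the seminorm $\gamma_t(x)=\tau(\int_0^tT_s\Gamma(x)\,ds)^{1/2}$. For $y\ge2t$ and $0<s<t$,
\[
AT_y\rho=T_s\Big(AT_y\rho+\int_0^t1_{\{v<s\}}A^2T_{y-v}\rho\,dv\Big).
\]
By Minkowski's inequality,
\[
\gamma_t(AT_y\rho)\le\|S_\Gamma(AT_y\rho)\|_1+\int_0^t\|S_\Gamma(A^2T_{y-v}\rho)\|_1\,dv\lesssim y^{-1}.
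\]
Applying \eqref{root} to $\Lambda=\frac1n\sum_{j<n}T_{jt}$ gives $\gamma_{nt}\ge\sqrt n\,\gamma_t$. With $n=\lfloor y/2t\rfloor$, the last bound improves to $\gamma_t(AT_y\rho)\lesssim t^{1/2}y^{-3/2}$. As $y\to\infty$, $T_y\rho$ converges in $D(A^{1/2})$ to an element of $\ker A$, where $\Gamma$ vanishes. Integration over $y>2t$ therefore gives $\gamma_t(p)\lesssim1$ for $p=T_{2t}\rho$.

Averaging \eqref{meyer} gives
\[
M_tp^2\le\frac1t\int_0^t\Big(|T_up|^2+2\int_0^tT_s\Gamma(T_up)\,ds\Big)du.
\]
Insert $T_up=p-\int_0^t1_{\{v<u\}}AT_vp\,dv$ and use Minkowski's inequality again:
\[
\tau(M_tp^2)^{1/2}\lesssim\|p\|_1+\gamma_t(p)+\int_0^t\big(\|AT_vp\|_1+\gamma_t(AT_vp)\big)\,dv\lesssim1.\qedhere
\]
\end{proof}

The second step is a change of aperture. We derive the doubling property that it needs from an entropy bound.

\begin{lemma}\label{aperture}
If $\M$ is commutative, then \eqref{iismall} implies {\rm(ii)}.
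\end{lemma}

\begin{proof}
At each point of the spectrum of $\M$, $T_u$ is integration against a probability measure. So the usual entropy inequalities hold pointwise. For a density $p$ put
\[
E_u(p)=T_u(p\log p)-T_up\log T_up\ge0.
\]
Jensen's inequality gives $E_u(p)\le T_up\,\log\big(T_u(p^2)/(T_up)^2\big)\le2(T_u(p^2))^{1/2}$. By \eqref{root}, $M_{t/2}T_{t/2}\le2M_t$ and \eqref{iismall}, we get $\tau E_{y/4}(T_y\rho)\lesssim1$ for all $y$. Also $E_{u+v}(p)=T_vE_u(p)+E_v(T_up)$. Adding along the times $(5/4)^k\sigma$ gives
\[
\tau E_u(T_\sigma\rho)\lesssim1+\log(u/\sigma),\qquad u\ge\sigma.
\]

Suppose $0\le\psi\le1$ and $\|T_\sigma\psi\|>\frac14$. Choose $\rho$ so that $p=T_\sigma\rho$ satisfies $\tau(p\psi)\ge\frac14$. Gibbs' inequality states that $T_u(p\chi)\le E_u(p)+T_up\,\log T_u(e^\chi)$. Take $\chi=\lambda\psi$ with $\lambda>0$, and integrate:
\[
\lambda/4\le\tau E_u(p)+\log(1+e^\lambda\|T_u\psi\|).
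\]
The choice $\lambda=4\tau E_u(p)+4$ forces $\|T_u\psi\|\ge e^{-\lambda}$. So there is a constant $d\ge1$ such that
\begin{equation}\label{decay}
\|T_u\psi\|\gtrsim(\sigma/u)^d,\qquad u\ge\sigma.
\end{equation}

Let $\phi\in\M^+$ and $m(s)=\|T_s\phi\|$, and fix $t$ with $m(t)>0$. Choose $s\le t$ with $s^dm(s)>\frac12\sup_{y\le t}y^dm(y)$. Put $\sigma=s/2d$. Since $(1-\frac1{2d})^d\ge\frac12$, we have $m(s-\sigma)<4m(s)$. So \eqref{decay} applies to $\psi=T_{s-\sigma}\phi/m(s-\sigma)$. As $m$ decreases, it gives $m(16t)\gtrsim(s/t)^dm(s)\ge\frac12m(t)$. We have proved
\begin{equation}\label{doubling}
\|T_t\phi\|\le C\|T_{16t}\phi\|,\qquad\phi\in\M^+.
\end{equation}

Let $\mathcal K$ be the convex set of $x$ such that $0\le x\le CT_{16t}\rho'$ for some density $\rho'$. For real $\phi\in\M$ we have $\sup_{x\in\mathcal K}\tau(x\phi)=C\|T_{16t}\phi_+\|$. By \eqref{doubling} and the Hahn-Banach theorem, $p=T_t\rho$ is an $L_1$ limit of elements $x_n\in\mathcal K$. The functions $\min(x_n,p)$ lie in $\mathcal K$ and converge to $p$ in $L_2$. By \eqref{iismall} at time $8t$, $\tau(M_{8t}x^2)^{1/2}\lesssim1$ on $\mathcal K$. Lower semicontinuity gives (ii).
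\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Necessity is Lemma \ref{geti}(a) for (a), and Lemmas \ref{small} and \ref{aperture} for (b). For sufficiency, Lemma \ref{chain} leaves only the upper bounds for $g_\T$ and $S_\Gamma$. The identifications of spaces then follow from Theorem \ref{A}, Lemma \ref{compare}(c) and the density of $H_1(\Pt)\cap L_2$.

(a) Assume (i). Let $b$ be a test family and $\vp=\int sAT_sb_s\ds$. By \eqref{test} and Lemma \ref{compare}(c), it suffices to prove $\|\vp\|_{BMO(\Pt)}\lesssim1$.

Fix $t$, and take $w$ and $U_u=e^{-uB}$ as in Lemma \ref{dil}. The operator $U_{nh}(I-U_h)$ has norm at most $2$ on $L_1(w\,d\mu)$. By (i), it has norm at most $cn^{-r}+1/n$ on $L_\infty(w\,d\mu)$. By the Riesz-Thorin theorem, its norm on $L_2(w)$ is at most $1$ for some $n=n(c,r)$. Lemma \ref{kato} gives $\|sBU_s\|\lesssim1$ on $L_2(w)$.

A bounded analytic contraction semigroup on a Hilbert space satisfies $\int\|sBU_sx\|^2\ds\le C\|x\|^2$, where $C$ depends only on $\sup_s\|sBU_s\|$ ([Mc86]). Apply this to the adjoint semigroup and dualize. Since $sAT_s=e^{s/t^2}(sBU_s-st^{-2}U_s)$, the element $\vp_0=\int_0^{t^2}sAT_sb_s\ds$ satisfies $\|\vp_0\|_w\lesssim1$. As $\rho$ is arbitrary, \eqref{ker} gives $\|P_{2t}|\vp_0|^2\|\lesssim1$.

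For $s\ge t^2$ put $\Theta_s=(I-P_{2t})sAT_s$. By analyticity on $L_1$,
\[
\|\Theta_s\|+\|s\Theta_s'\|\lesssim\|(I-P_{2t})T_{s/2}\|\lesssim\int\pi_{2t}(u)\min(1,u/s)\,du\lesssim t/\sqrt s.
\]
So \eqref{block} gives $\|(I-P_{2t})(\vp-\vp_0)\|\lesssim1$. This proves (a).

(b) Assume (ii). Then (i) holds by Lemma \ref{geti}(b). Let $\mathcal E$ be the set of all $a-T_ta$ with $t>0$ and $|a|\le T_t\rho$ for some density $\rho$. By Lemma \ref{atoms} and (ii), $\|S_\Gamma(\cdot)\|_1\lesssim1$ on $\mathcal E$. The same bound then holds on its closed absolutely convex hull in $L_2$.

Let $\vp\in L_2$ lie in the polar of $\mathcal E$. This means that $\|T_t|\vp-T_t\vp|\|\le1$ for all $t$. Then $\vp_n=(T_{2^{-n}}-T_{2^n})\vp$ is bounded, and $\|\vp_n\|_{BMO_1(\T)}\le2$. Lemma \ref{compare}(b), Corollary \ref{JN} and Lemma \ref{compare}(c) give $\|\vp_n\|_{BMO(\T)}\lesssim1$. Every $f\in L_1^0\cap L_2$ is orthogonal to $\ker A$. Hence
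\[
|\la f,\vp\ra|=\lim_n|\la f,\vp_n\ra|\lesssim\|f\|_{*,\T}.
\]
The bipolar theorem now gives $\|S_\Gamma(f)\|_1\lesssim\|f\|_{*,\T}$.
\end{proof}

\begin{example}
Theorem \ref{A} is false with $\T$ in place of $\Pt$, even if $\Gamma_2\ge0$. For the Ornstein-Uhlenbeck semigroup on $\mathbb R$, $T_t\vp(x)$ is a Gaussian average centered at $e^{-t}x$ with bounded variance. Let $s\ne t$, and take $\vp=\operatorname{sgn}(\cdot-m)$ with $m=(e^{-s}+e^{-t})x/2$. Letting $x\to\infty$ shows that $\|T_s-T_t\|=2$ on $L_\infty$, and hence on $L_1$. So (i) fails, contrary to a statement in [M12, Example 2]. Both equivalences in Theorem \ref{B} fail with it, while Theorem \ref{A} applies.
\end{example}

\begin{example}
Heat semigroups with Gaussian upper bounds on doubling manifolds satisfy (ii); see [M12, Example 1]. Theorem \ref{B}(b) applies to them whatever their curvature. The Cauchy semigroup on $\mathbb R$ satisfies (i) by \eqref{ker}. It fails (ii), because $M_{8t}|T_t\rho|^2$ decays no faster than $|x|^{-2}$. So the two parts of Theorem \ref{B} describe different classes.
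\end{example}

\section{Extension of Theorem \ref{B} to the noncommutative setting}

Theorem \ref{A} has been proved for the column spaces of any semifinite algebra. The row version follows by taking adjoints. In Theorem \ref{B}, commutativity was used in the Riesz-Thorin step, in Corollary \ref{JN} and in Lemma \ref{aperture}. Mei's noncommutative theorem ([M12, Section 3]) assumes $\Gamma_2\ge0$, (i) and the following stronger form of (ii).
\begin{itemize}
\item[(ii$'$)] $\tau\big(M_{8t}|h(T_t\rho)^{1/2}|^2\big)^{1/2}\le c\|h\|_2$ for all $t>0$, $h\in L_2$ and densities $\rho$.
\end{itemize}
Here too the last hypothesis suffices for the duality.

\begin{theorem}
Let $\T$ be a standard semigroup on a semifinite von Neumann algebra.
\begin{itemize}
\item[(a)] Under {\rm(i)}, and in particular under {\rm(ii)}, $BMO(\T)=H_1(\Pt)^*$.
\item[(b)] Under {\rm(ii$'$)}, $H_1^S(\T)=H_1(\T)=H_1(\Pt)$, and the dual of this space is $BMO(\T)$.
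\item[(c)] The norm equivalence in Theorem \ref{B}(a) implies {\rm(i)}. The one in Theorem \ref{B}(b) implies \eqref{iismall}.
\end{itemize}
\end{theorem}

\begin{proof}
Part (a) follows from Theorem \ref{A} and Lemmas \ref{compare}(c) and \ref{geti}(b). Part (c) is Lemmas \ref{geti}(a) and \ref{small}.

For (b), the choice $h=(T_t\rho)^{1/2}$ gives (ii). Let $\mathcal E$ consist of the elements $a-T_ta$ with $a=h(T_t\rho)^{1/2}$ as in \eqref{atom}. Lemma \ref{atoms} and (ii$'$) bound $\|S_\Gamma(\cdot)\|_1$ on $\mathcal E$. If $\vp\in L_2$ lies in the polar of $\mathcal E$, then $\|T_t|\vp-T_t\vp|^2\|\le1$ for all $t$. So $\vp_n=(T_{2^{-n}}-T_{2^n})\vp$ belongs to $\M$, with $\|\vp_n\|_{BMO(\T)}\le2$. The bipolar argument above gives $\|S_\Gamma(f)\|_1\lesssim\|f\|_{*,\T}$. Now apply Lemma \ref{chain} and part (a).
\end{proof}

We do not know whether the two characterizations in Theorem \ref{B} hold as stated for noncommutative algebras.

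\begin{example}
Let $G$ be a discrete group, and let $\psi$ be a real symmetric conditionally negative function on $G$ with $\psi(e)=0$. Theorem \ref{A} applies to $P_t\lambda_g=e^{-t\sqrt{\psi(g)}}\lambda_g$ on the group von Neumann algebra, with constants independent of $G$ and $\psi$. The cocycle of $\psi$ need not be finite dimensional, as it is in the duality announced in [M12, Example 3]. In particular, the word length on a free group is allowed.
\end{example}

\begin{thebibliography}{HLMMY}
\bibitem[DY05]{DY} X. T. Duong, L. Yan, Duality of Hardy and BMO spaces associated with operators with heat kernel bounds, J. Amer. Math. Soc. 18 (2005), 943--973.
\bibitem[FHW23]{FHW} Z. Fan, G. Hong, W. Wang, Operator-valued Hardy spaces and BMO spaces on spaces of homogeneous type, arXiv:2311.15775.
\bibitem[FS72]{FS} C. Fefferman, E. M. Stein, $H^p$ spaces of several variables, Acta Math. 129 (1972), 137--193.
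\bibitem[HLMMY]{HL} S. Hofmann, G. Lu, D. Mitrea, M. Mitrea, L. Yan, Hardy spaces associated to non-negative self-adjoint operators satisfying Davies-Gaffney estimates, Mem. Amer. Math. Soc. 214 (2011), no. 1007.
\bibitem[HM09]{HM} S. Hofmann, S. Mayboroda, Hardy and BMO spaces associated to divergence form elliptic operators, Math. Ann. 344 (2009), 37--116.
\bibitem[HXZ24]{HXZ} G. Hong, Z. Xu, H. Zhang, Best constants in the vector-valued Littlewood-Paley-Stein theory, arXiv:2401.13932.
\bibitem[JLX06]{JLX} M. Junge, C. Le Merdy, Q. Xu, $H^\infty$ functional calculus and square functions on noncommutative $L^p$-spaces, Ast\'erisque 305 (2006).
\bibitem[JM12]{JM} M. Junge, T. Mei, BMO spaces associated with semigroups of operators, Math. Ann. 352 (2012), 691--743.
\bibitem[K70]{K} T. Kato, A characterization of holomorphic semigroups, Proc. Amer. Math. Soc. 25 (1970), 495--498.
\bibitem[LLL26a]{La} B. Li, Ji Li, Jinxia Li, A geometry-independent endpoint estimate for the Littlewood-Paley $g$-function generated by the Poisson semigroup, arXiv:2610.21847.
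\bibitem[LLL26b]{Lb} X. Lai, B. Li, Ji Li, Optimal orders for Hilbert-valued Littlewood-Paley functions of symmetric semigroups, arXiv:2611.10710.
\bibitem[Mc86]{Mc} A. McIntosh, Operators which have an $H_\infty$ functional calculus, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.
\bibitem[M07]{M07} T. Mei, Operator valued Hardy spaces, Mem. Amer. Math. Soc. 188 (2007), no. 881.
\bibitem[M08]{M08} T. Mei, Tent spaces associated with semigroups of operators, J. Funct. Anal. 255 (2008), 3356--3406.
\bibitem[M12]{M12} T. Mei, An $H_1$-BMO duality theory in the framework of semigroups of operators, arXiv:1204.5082. All comparisons above are with the 2012 text. The record is also listed as \emph{Dimension-Free $H^1$-BMO Duality --- An Endpoint of Stein's Universal Littlewood-Paley Theory}. We have not seen a text with that title and claim no priority over it.
\bibitem[PX97]{PX} G. Pisier, Q. Xu, Non-commutative martingale inequalities, Comm. Math. Phys. 189 (1997), 667--698.
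\bibitem[SV07]{SV} L. Slavin, A. Volberg, Bellman function and the $H^1$-BMO duality, Contemp. Math. 428, Amer. Math. Soc., 2007.
\bibitem[St70]{St} E. M. Stein, Topics in Harmonic Analysis Related to the Littlewood-Paley Theory, Princeton Univ. Press, 1970.
\bibitem[U76]{U} A. Uhlmann, The ``transition probability'' in the state space of a $*$-algebra, Rep. Math. Phys. 9 (1976), 273--279.
\bibitem[X25]{X} Q. Xu, Holomorphic functional calculus and vector-valued Littlewood-Paley-Stein theory for semigroups, J. Eur. Math. Soc. 27 (2025).
\end{thebibliography}

\end{document}
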